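# Isoparametric hypersurfaces in noncompact symmetric spaces of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isoparametric hypersurface in a symmetric space of noncompact type is homogeneous, a cylinder in Iwasawa coordinates, or the extension of a hypersurface in a rank one boundary component. This completes the classification in every such space with no factor $\mathbb OH^2$ or $Sp_{p,q}/Sp_pSp_q$, $p\ne q$.

## 1. Introduction

A hypersurface is *isoparametric* if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. Throughout, $X$ is the product of a symmetric space of noncompact type and a Euclidean space (possibly a point).

**Previous results.** Isoparametric hypersurfaces were classified in $\mathbb R^n$ by Segre [Se], in $\mathbb RH^n$ by Cartan [Ca], and in $\mathbb CH^n$ by Díaz-Ramos, Domínguez-Vázquez and Sanmartín-López [DDS]. In higher rank, the known classifications concern products of two space forms:

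- $\mathbb RH^2\times\mathbb RH^2$, by Gao, Ma and Yao [GMY];
- $\mathbb RH^n\times\mathbb R^m$, by de Lima and Pipoli [LP] and Tan, Xie and Yan [TXY] (see also [CLY]);
- $\mathbb RH^m\times\mathbb RH^n$, by Li, Tan and Yao [LTY].

To my knowledge, no classification was known in any irreducible $X$ of rank at least two.

*Homogeneous* hypersurfaces, that is, hypersurface orbits of closed groups of isometries, are classified in every $X$. This was completed by Sanmartín-López and Solonenko [SS], building on [BT, DDO], and by Otero, Solonenko and Tamaru [OST] when there is a Euclidean factor.

Two constructions produce inhomogeneous examples in higher rank. Fix $o\in X$ and an Iwasawa decomposition $X=NA\cdot o$, where $A$ includes the Euclidean translations. Let $\Sigma^+$ be the positive roots and $\rho$ their half sum with multiplicities.

*Cylinders* (Domínguez-Vázquez and Sanmartín-López [DS]). The map $\eta:X\to\mathfrak a$, $n\exp(Z)o\mapsto Z$, is a Riemannian submersion, and
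$$\Delta(\bar u\circ\eta)=\big(\Delta\bar u-2\rho(\nabla\bar u)\big)\circ\eta. \tag{1.1}$$
Hence $\{|\mathrm{pr}_{\mathfrak v}\eta|=r\}$ is isoparametric for every $r>0$ and every subspace $\mathfrak v\subset\ker\rho$ with $\dim\mathfrak v\ge2$. We call it an *Iwasawa cylinder*.

*Canonical extensions* (Domínguez-Vázquez [DV]). A simple root $\alpha$ determines a totally geodesic rank one subspace $X_\alpha$, its boundary component, and a subalgebra
$$\mathfrak s_\alpha=\ker\alpha\oplus\bigoplus_{\beta\in\Sigma^+\setminus\mathbb R\alpha}\mathfrak g_\beta .$$
The orbits of $\mathfrak s_\alpha$ are minimal and are the fibres of a Riemannian submersion $\pi_\alpha:X\to X_\alpha$ [Ta, DV]. So $\pi_\alpha^{-1}(M')$ is isoparametric if and only if $M'$ is.

We prove that there are no other examples. Neither completeness nor any condition on the principal curvatures is assumed.

**Theorem.** *A connected hypersurface $M\subset X$ is isoparametric if and only if, for some base point and Iwasawa decomposition, one of the following holds.*

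- **(A)** *$M$ is an open part of a homogeneous hypersurface.*
- **(B)** *$M$ is an open part of an Iwasawa cylinder.*
- **(C)** *For some simple root $\alpha$, $M$ is locally of the form $\pi_\alpha^{-1}(M')$ with $M'\subset X_\alpha$ isoparametric.*

**Corollary.** *Suppose that no de Rham factor of $X$ is $\mathbb OH^2$ or $Sp_{p,q}/Sp_pSp_q$ with $p\neq q$.*

1. *The connected isoparametric hypersurfaces of $X$ are exactly the connected open parts of the homogeneous hypersurfaces and of the tubes around the orbits through $o$ of the subalgebras $(\mathfrak a\oplus\mathfrak n)\ominus\mathfrak v$, up to isometry. Here $\dim\mathfrak v\ge2$, and either $\mathfrak v\subset\ker\rho$, or $\mathfrak v\subset\mathfrak g_\alpha$ for a simple root $\alpha$ with $2\alpha\in\Sigma^+$.*
2. *Let $X$ be of noncompact type with reduced root system. All its connected isoparametric hypersurfaces satisfy (A) if and only if $\operatorname{rank}X\le2$.*
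3. *A connected isoparametric hypersurface with constant principal curvatures satisfies (A).*

For example, part 1 covers $SL_n(\mathbb R)/SO_n$, all bounded symmetric domains, and arbitrary products of real and complex hyperbolic spaces. Part 2 gives homogeneity in $SL_3(\mathbb R)/SO_3$, in $G_2^2/SO_4$, and in all complex hyperbolic quadrics. For the excluded spaces, the Theorem reduces the classification to $\mathbb HH^n$ and $\mathbb OH^2$. Those rank one problems are not solved here.

**Method.** The key idea of [LTY] is to couple the normal flow with a second geodesic flow. The resulting Jacobi determinant separates, and self-adjointness of the shape operator then forces it to be a monomial. We extend this separation to the whole parallel set of a normal geodesic (Lemma 2). Their stable polynomial argument becomes a statement about Newton polytopes (Lemma 3), in the spirit of [Br]. It is formulated using a Lagrangian Gauss map, as in Palmer's work on spheres [Pa].

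The main new step turns the monomial identity into isometries (Proposition 5). Translation along a flat multiplies the Taylor coefficients of the Gauss image by real exponentials. These coefficients are bounded a priori, so they cannot change.

## 2. Preliminaries

Let $G$ be the product of the translation group of the Euclidean factor and the connected isometry group of the other factor. Each $x\in X$ gives a Cartan decomposition $\mathfrak g=\mathfrak k_x\oplus\mathfrak p_x$, and we identify $\mathfrak p_x$ with $T_xX$. There is an invariant nondegenerate form $\langle\,,\rangle$ on $\mathfrak g$ that restricts to the metric on every $\mathfrak p_x$. On each simple ideal it is a positive multiple of the Killing form.

At the base point $o$ we drop the subscript, and write $K$ for the isotropy group and $\theta$ for the Cartan involution. For a root $\beta$, put $\mathfrak p_\beta=\mathfrak p\cap(\mathfrak g_\beta+\mathfrak g_{-\beta})$. An *Iwasawa algebra* is a conjugate of $\mathfrak a\oplus\mathfrak n$. Besides basic structure theory [He], we use three standard facts.

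- **(F1)** If $\mathfrak s$ is an Iwasawa algebra and $x\in X$, then $\mathfrak s\cap\mathfrak p_x$ is maximal abelian in $\mathfrak p_x$. The ideal $[\mathfrak s,\mathfrak s]$ is the sum of its positive root spaces for some ordering, and is orthogonal to $\mathfrak s$.
- **(F2)** A solvable subalgebra whose elements have only real $\operatorname{ad}$-eigenvalues on $\mathfrak g$ lies in an Iwasawa algebra [Mo].
- **(F3)** For a vector field $W$, the differential of $x\mapsto\exp_xW$ is, up to parallel transport,
$$\cosh(\operatorname{ad}W)+\frac{\sinh(\operatorname{ad}W)}{\operatorname{ad}W}\circ\nabla W .$$

Until Section 8 we work in a small connected collar $U$ of a piece of $M$, with $o\in M$. We freely move $o$ in $M$ and shrink $U$. The signed distance $u$ from $M$ satisfies
$$|\nabla u|=1,\qquad \Delta u=h(u). \tag{2.1}$$
Since $M$ has constant mean curvature, $M$, $u$ and $h$ are real analytic. Put $\xi=\nabla u$ and $B=\nabla\xi$, and define $f$ by $f'=hf$, $f(0)=1$. The time $t$ flow of $\xi$ has Jacobian $f(u+t)/f(u)$.

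**The Gauss map.** Let $\Gamma(x)\in\mathfrak p_x\subset\mathfrak g$ correspond to $\xi(x)$. Then
$$d\Gamma_x(v)=[v,\Gamma(x)]+Bv\qquad(v\in\mathfrak p_x), \tag{2.2}$$
so $\Gamma$ is constant along normal geodesics. The derivative of $u$ along a Killing field $E\in\mathfrak g$ is $\langle E,\Gamma\rangle$. Thus
$$\mathfrak h:=\Gamma(U)^\perp$$
is the subalgebra of $\mathfrak g$ annihilating $u$. By analyticity it does not change when $U$ shrinks. Put
$$H=\Gamma(o),\quad \mathfrak l=\ker\operatorname{ad}H,\quad V=[\mathfrak g,H],\quad \mathfrak p_0=\mathfrak p\cap\mathfrak l,\quad \mathfrak p_1=\mathfrak p\cap V .$$

Fix a closed Weyl chamber in $\mathfrak p$ containing $H$. The *type* $\mu(x)$ is the point of this chamber conjugate to $\Gamma(x)$. Choose $o$ where the fewest simple roots vanish on $\mu$. After shrinking $U$, the set $\mu(U)$ lies in one open face, whose span we call $\mathfrak c$. All points of this face have the same stabilizer $G_H$.

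We can therefore write $x=g(x)o$ and $\Gamma(x)=\operatorname{Ad}(g(x))\mu(x)$, with $g:U\to G$ analytic and $g(o)=e$. Let $\kappa_v$ be the $\mathfrak k$-part of $g^{-1}dg(v)$. In the frame $g$,
$$Bv=d\mu(v)+[\kappa_v,\mu],\qquad d\mu(v)\in\mathfrak c\subset\mathfrak p_0,\quad[\kappa_v,\mu]\in\mathfrak p_1. \tag{2.3}$$
Since $B$ is symmetric, $\mu$ is constant if and only if $B\mathfrak p_0=0$ everywhere.

**Lemma 1.** *For every solution of (2.1) near a point $x$ and every $k\geq1$, the number $|\nabla^ku|(x)$ is bounded in terms of $X$, $k$ and $\max_{j\le2k}|h^{(j)}(u(x))|$ alone.*

*Proof.* Solve $\Psi''+h\Psi'=0$ with $\Psi=0$ and $\Psi'=1$ at $u(x)$. Then $\psi=\Psi(u)$ is harmonic. Because the curvature is parallel, the Ricci identity gives $\Delta\nabla^j\psi=R_j\nabla^j\psi$ with a parallel endomorphism $R_j$. For a parallel quadratic form $q$ on $j$-tensors,
$$\Delta\, q(\nabla^j\psi)=2\sum_i q(\nabla_{e_i}\nabla^j\psi)+2q(R_j\nabla^j\psi,\nabla^j\psi).$$
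By induction,
$$\Delta^k(\psi^2)=2^k|\nabla^k\psi|^2+\sum_{j<k}q_{kj}(\nabla^j\psi),$$
with parallel quadratic forms $q_{kj}$ depending only on $X$. The left side equals $\big((\partial^2+h\partial)^k\Psi^2\big)(u)$. This bounds $|\nabla^k\psi|(x)$ inductively, and $u=\Psi^{-1}(\psi)$. ∎

## 3. The Gauss image and its determinant

The closed orbit $\mathcal O=\operatorname{Ad}(G)H$ carries the invariant symplectic form $\omega_P([E,P],W)=\langle E,W\rangle$. For a Lagrangian subspace $T\subset T_P\mathcal O$ and $E\in\mathfrak g$,
$$[E,P]\in T\iff E\perp T. \tag{3.1}$$
In particular, an $\operatorname{ad}H$-invariant Lagrangian subspace of $V=T_H\mathcal O$ is null for $\langle\,,\rangle$, so it meets $\mathfrak p$ trivially.

For a linear map $B:\mathfrak p_1\to\mathfrak p_1$, put $T(B)=\{[v,H]+Bv:v\in\mathfrak p_1\}$. We have
$$\omega([v,H]+Bv,\,[w,H]+Bw)=\langle v,Bw\rangle-\langle Bv,w\rangle. \tag{3.2}$$
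So the Lagrangian subspaces of $V$ meeting $\mathfrak p$ trivially are exactly the $T(B)$ with $B$ symmetric. If $u$ has constant type, (2.2) shows that $\Gamma$ has constant rank. Its *Gauss image* $\Lambda=\Gamma(U)$ is then an analytic Lagrangian submanifold of $\mathcal O$, which we may take to be a ball.

Conversely, let $\Lambda\ni H$ be an analytic Lagrangian ball in $\mathcal O$, and put
$$\tilde\Lambda=\{(x,P):P\in\Lambda\cap\mathfrak p_x\}.$$
This is the restriction to $\Lambda$ of the bundle $G/K_H\to G/G_H$, whose fibre over $H$ is $\exp(\mathfrak p_0)o$. So $\tilde\Lambda$ is contractible, of dimension $\dim X$.

The projection $\tilde\Lambda\to X$ is a local diffeomorphism at $(x,P)$ exactly when $T_P\Lambda\cap\mathfrak p_x=0$. There its inverse defines a unit vector field of constant type, parallel along the fibres. Formulas (2.2) and (2.3) apply to this field, and its covariant derivative is symmetric by (3.2). It is therefore the gradient of a local distance function with Gauss image open in $\Lambda$.

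We need the following consequence of the implicit function theorem.

**(J)** Consider a family of Lagrangian germs at $H$ whose tangent spaces equal, or converge to, a space $T'$ with $T'\cap\mathfrak p=0$. Choose a complement $C$ of $T'$ in $\mathfrak g$, and write the germs as graphs $\{H+w+F(w)\}$ of maps $F:T'\to C$.

- If the derivatives of the distance functions at $o$ are bounded in each positive order, so are the Taylor coefficients of the maps $F$. To see this, parametrize the germs by $v\mapsto\Gamma(\exp(v)o)$, $v\in\mathfrak p_1$.
- If the Taylor coefficients converge to those of another Lagrangian germ, then the derivatives of the distance functions at $o$ converge to those of its distance function.

For a Lagrangian $T=T(B)$ and $Z\in\mathfrak p_0$, let $d_T(Z)$ be the determinant of
$$\mathrm{pr}_{\mathfrak k}\circ e^{-\operatorname{ad}Z}:T\to\mathfrak k\cap V,$$
normalized by $d_T(0)=1$. Explicitly,
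$$d_T(Z)=\det{}_{\mathfrak p_1}\big(\cosh(\operatorname{ad}Z)+(\operatorname{ad}H)^{-1}\sinh(\operatorname{ad}Z)B\big).$$
If $[Y,Z]=0$ and $d_T(Y)\ne0$, the definition gives
$$d_T(Y+Z)=d_T(Y)\,d_{e^{-\operatorname{ad}Y}T}(Z). \tag{3.3}$$

If $u$ has constant type and $T=T_H\Lambda$, then (F3) gives $f(t)=d_T(tH)$. Thus $f$ extends to $\mathbb R$ as a linear combination of real exponentials.

**Lemma 2 (separation).** *Let $u$ be a solution of (2.1) of constant type, and let $T=T_H\Lambda$. If $Z\in\mathfrak p_0$ and $d_T(Z)\ne0$, then the germ $e^{-\operatorname{ad}Z}\Lambda$ at $H$ is the Gauss image of a distance function $u_Z$ near $o$ with*
$$u_Z(o)=\langle Z,H\rangle,\qquad f(u_Z)\Delta u_Z=f'(u_Z).$$
*Moreover,*
$$d_T(Y+tH)=d_T(Y)f(t)\qquad(Y\in\mathfrak p_0,\ Y\perp H). \tag{3.4}$$

*Proof.* On $\tilde\Lambda$, the analytic 1-form $\langle P,dx\rangle$ equals $du$ near $(o,H)$. It is therefore closed, and equals $d\tilde u$ for an analytic extension $\tilde u$ of $u$.

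Let $\Omega$ be the pullback of the volume form of $X$, and let $\tilde\xi$ generate the flow $(x,P)\mapsto(\exp(tP)x,P)$. The identity
$$f(\tilde u)\,\mathcal L_{\tilde\xi}\Omega=f'(\tilde u)\,\Omega$$
holds near $(o,H)$ by (2.1), hence everywhere.

At $(\exp(Z)o,H)$ we have $\tilde u=\langle Z,H\rangle$, and the projection to $X$ is a local diffeomorphism because $d_T(Z)\neq0$. Translating by $\exp(-Z)$ gives $u_Z$.

For small $Y\perp H$, the normal Jacobian of $u_Y$ at $o$ is therefore $f(t)$. By (3.3) it also equals $d_T(Y+tH)/d_T(Y)$. Analyticity gives (3.4) for all $Y\perp H$. ∎

**Lemma 3 (no cancellation).** *Let $T\subset V$ be Lagrangian with $T\cap\mathfrak p=0$. Let $\mathfrak b\subset\mathfrak p$ be an abelian subspace containing $H$, and let $Y\in\mathfrak b$. If $d_T(Z+sY)=e^{cs}d_T(Z)$ for some constant $c$ and all $Z\in\mathfrak b$, $s\in\mathbb R$, then $[Y,T]\subset T$.*

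*Proof.* Represent $T$ by $\tau\in\bigwedge^{\dim T}V$, and decompose $\tau=\sum\tau_\lambda$ into nonzero $\mathfrak b$-weight vectors. Then
$$d_T(Z)=\sum c_\lambda e^{-\lambda(Z)},$$
where $c_\lambda$ is the image of $\tau_\lambda$ in the top exterior power of $\mathfrak k\cap V$.

Let $\lambda$ be a vertex of the convex hull of these weights. For suitable $Z\in\mathfrak b$, the spaces $e^{-s\operatorname{ad}Z}T$ converge as $s\to\infty$ to a subspace represented by $\tau_\lambda$. This subspace is Lagrangian and $\operatorname{ad}H$-invariant, so it meets $\mathfrak p$ trivially. Hence $c_\lambda\ne0$.

The hypothesis now gives $\lambda(Y)=-c$ for every vertex, and so for every weight. Thus $\tau$ is an eigenvector of $Y$. ∎

## 4. Horospherical Lagrangians

**Lemma 4.** *Let $\Lambda\subset\mathcal O$ be an analytic Lagrangian germ at $H$ with $[P,T_P\Lambda]\subset T_P\Lambda$ for all $P\in\Lambda$. Then $\Lambda$ is the germ of $\operatorname{Ad}(N)H$ for some Iwasawa algebra $\mathfrak a\oplus\mathfrak n$ with $H\in\mathfrak a\subset\mathfrak p$.*

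*Proof.* Let $\mathfrak u_P^+$ and $\mathfrak u_P^-$ be the sums of the positive and of the negative eigenspaces of $\operatorname{ad}P$. Let $\mathfrak q_P^\pm=(\mathfrak u_P^\pm)^\perp$ be the corresponding parabolic subalgebras. The equivariant maps $\pi_\pm:P\mapsto\mathfrak q_P^\pm$ from $\mathcal O$ to flag manifolds have differentials $[E,P]\mapsto E+\mathfrak q_P^\pm$, with kernels $\mathfrak u_P^\pm$.

By hypothesis, $T_P\Lambda=\mathfrak m_P^+\oplus\mathfrak m_P^-$, where $\mathfrak m_P^\pm=T_P\Lambda\cap\mathfrak u_P^\pm$. The two dimensions are upper semicontinuous with constant sum, so they are locally constant. After shrinking, $(\pi_+,\pi_-)$ identifies $\Lambda$ with a product $\Lambda_+\times\Lambda_-$ of connected submanifolds. By (3.1), the conormal space of $\Lambda_\pm$ at $\pi_\pm(P)$ is
$$(T_P\Lambda+\mathfrak q_P^\pm)^\perp=\mathfrak m_P^\pm .$$
In particular, $\mathfrak m_P^\pm$ depends only on $\pi_\pm(P)$.

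Fix $P\in\Lambda$, and let $\Phi$ be the fibre of $\pi_+|_\Lambda$ through $P$. Its tangent space is constant, so $\Phi$ is open in $P+\mathfrak m_P^+$. The vector field $Q\mapsto[P,Q]$ is therefore tangent to $\Phi$. Since $\pi_-(\Phi)=\Lambda_-$, the vector field induced by $P$ on the flag manifold is tangent to $\Lambda_-$. Equivalently, $P\perp\mathfrak m_Q^-$ for all $Q\in\Lambda$.

Hence $\langle P,\cdot\rangle$ is constant on each fibre of $\pi_-|_\Lambda$. Each such fibre meets $\Phi$, where $\langle P,\cdot\rangle=1$ because $P\perp\mathfrak u_P^+$. Consequently
$$\langle P,Q\rangle=1\qquad\text{for all }P,Q\in\Lambda .$$

Let $\mathfrak i$ be the span of the differences $P-Q$, which is also the sum of the spaces $T_Q\Lambda$. It is null for $\langle\,,\rangle$. By (3.1), $[P,Q]\in T_Q\Lambda$. Since also $[Q,T_Q\Lambda]=T_Q\Lambda$, the span $\mathfrak r=\mathbb RH+\mathfrak i$ of $\Lambda$ is a subalgebra with $[\mathfrak r,\mathfrak r]=\mathfrak i$.

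A nonzero semisimple subalgebra cannot be null: its complexification contains an $\mathfrak{sl}_2$-triple, whose semisimple element has positive square. So $\mathfrak i$, and hence $\mathfrak r$, is solvable. By Lie's theorem, $\operatorname{ad}(cH+E)$ has the same eigenvalues as $c\operatorname{ad}H$ for $E\in\mathfrak i$, and these are real.

By (F2) and (F1), $\mathfrak r\subset\mathfrak a\oplus\mathfrak n$ for an Iwasawa algebra with $H\in\mathfrak a\subset\mathfrak p$. Then $\mathfrak n\perp\Lambda$, so $\mathfrak n$ is tangent to $\Lambda$ by (3.1). Finally, $\dim[\mathfrak n,H]=\frac12\dim V=\dim\Lambda$. ∎

## 5. From the determinant to isometries

In this section and the next, $u$ is a solution of (2.1) of constant type. Put $T=T_H\Lambda$ and $T_t=e^{-t\operatorname{ad}H}T$. As in Lemma 3, the limit $T_\infty=\lim_{t\to\infty}T_t$ exists and is an $\operatorname{ad}H$-invariant Lagrangian. So $T_\infty\cap\mathfrak p=0$.

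**Proposition 5.** *There is an Iwasawa algebra $\mathfrak a\oplus\mathfrak n$ with $H\in\mathfrak a\subset\mathfrak p$ such that, with $\mathfrak a_0=\mathfrak a\cap H^\perp$,*
$$T_\infty=\mathfrak n\cap V\qquad\text{and}\qquad\mathfrak a_0\oplus(\mathfrak n\cap\mathfrak l)\subset\mathfrak h .$$

*Proof. Step 1: the limit at infinity.* Since $f$ is a combination of real exponentials, $f(t)\neq0$ for large $t$. As $t\to\infty$, the function $h=f'/f$ tends to a constant $c$ and all its derivatives tend to $0$. By Lemmas 1 and 2, the derivatives of $u_{tH}$ at $o$ of each positive order stay bounded.

Choose an $\operatorname{ad}H$-invariant complement $C$ of $T_\infty$ in $\mathfrak g$. It is complementary to $T_t$ for large $t$, hence to $T$. So $\Lambda$ is the graph of an analytic germ $F:T_\infty\to C$, and $e^{-t\operatorname{ad}H}\Lambda$ is the graph of
$$F_t=e^{-t\operatorname{ad}H}\circ F\circ e^{t\operatorname{ad}H}.$$
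In eigenbases, each Taylor coefficient of $F_t$ is that of $F$ times some $e^{bt}$ with $b\in\mathbb R$. By (J), $b\le0$ for every nonzero coefficient. Thus $F_t$ converges coefficientwise to the subseries $F_\infty$ of terms with $b=0$. This subseries converges because the series of $F$ converges absolutely.

Let $\Lambda_\infty$ be the graph of $F_\infty$. Its tangent space at $H$ is $T_\infty$. It lies in $\mathcal O$ and is Lagrangian, since both conditions are analytic identities that hold to infinite order at $H$. By (J), its distance function satisfies $\Delta u_\infty=c$ to infinite order at $o$, hence identically.

The normal Jacobian of $u_\infty$ is therefore $e^{ct}$ at every point. Apply Lemma 3 at each point, with $\mathfrak b$ the normal line. It shows that $\Lambda_\infty$ satisfies the hypothesis of Lemma 4. We obtain $\mathfrak a\oplus\mathfrak n$ with $T_\infty=[\mathfrak n,H]=\mathfrak n\cap V$.

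*Step 2: $\mathfrak a_0$ preserves $T$.* For $Y\in\mathfrak a_0$ and large $t$, formulas (3.3) and (3.4) give $d_T(Y)=d_{T_t}(Y)$. Since $T_\infty$ is $\mathfrak a$-invariant, letting $t\to\infty$ yields
$$d_T(Y)=\exp\big(-\operatorname{tr}(\operatorname{ad}Y|_{T_\infty})\big).$$
By (3.4), Lemma 3 now applies with $\mathfrak b=\mathfrak a$. Hence $[\mathfrak a_0,T]\subset T$.

*Step 3: $\mathfrak a_0$ preserves $\Lambda$.* For every $Y\in\mathfrak a_0$, the function $u_Y$ exists, solves (2.1), and vanishes at $o$. By Lemma 1, its derivatives at $o$ are bounded independently of $Y$.

Write $\Lambda$ as a graph over $T$ with values in an $\mathfrak a_0$-invariant complement. Passing to $e^{-\operatorname{ad}Y}\Lambda$ multiplies each Taylor coefficient, in eigenbases, by $e^{\lambda(Y)}$ for some real linear form $\lambda$. By (J) the result is bounded on all of $\mathfrak a_0$, so $\lambda=0$ for every nonzero coefficient.

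Thus $\mathfrak a_0$ is tangent to $\Lambda$. By (3.1), $\langle Y,\cdot\rangle$ is constant on $\Lambda$, with value $\langle Y,H\rangle=0$. This proves $\mathfrak a_0\subset\mathfrak h$.

*Step 4.* Let $n\in\exp(\mathfrak n\cap\mathfrak l)$ be close to $e$. Then $(no,H)\in\tilde\Lambda$ is close to $(o,H)$, so $\Gamma(no)=H$. Repeat Steps 2 and 3 at the base point $no$, for the function $u-u(no)$. The spaces $T$ and $T_\infty$ are unchanged, and $\operatorname{Ad}(n)\mathfrak a\subset\mathfrak p_{no}$ preserves $T_\infty$. We get $\operatorname{Ad}(n)\mathfrak a_0\subset\mathfrak h$.

Differentiating gives $[\mathfrak n\cap\mathfrak l,\mathfrak a_0]\subset\mathfrak h$. A root that vanishes on $H$ cannot vanish on $\mathfrak a_0$, so this bracket equals $\mathfrak n\cap\mathfrak l$. ∎

## 6. Constant type

The normal space at $x$ to the orbit of $\mathfrak h$ is $\mathfrak h^\perp\cap\mathfrak p_x$.

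**Proposition 6.** *Suppose that $u$ has constant type and that all orbits of $\mathfrak h$ in $X$ have codimension at least two. Then $\mathfrak s_\alpha\subset\mathfrak h$ for some Iwasawa algebra and some simple root $\alpha$.*

*Proof.* By (3.1), $\mathfrak h$ is tangent to $\Lambda$. Choose $o$ so that $\dim[\mathfrak h,H]$ is maximal on $\Lambda$, and take $\mathfrak a\oplus\mathfrak n$ from Proposition 5. A superscript $\gamma$ will denote a weight space of $\mathfrak a_0$.

*Step 1: $H$ is proportional to a root.* Near $H$, the orbits of $\mathfrak h$ foliate $\Lambda$. The algebra $\mathfrak a_0\subset\mathfrak h$ fixes $H$ and preserves every local leaf, so it acts trivially on $T/[\mathfrak h,H]$. Hence
$$T^\gamma=[\mathfrak h^\gamma,H]\qquad(\gamma\ne0). \tag{6.1}$$

Take $t$ large, so that $V=T_t\oplus\mathfrak p_1$, and put $\mathfrak h_t=e^{-t\operatorname{ad}H}\mathfrak h$. Let $\gamma\neq0$. For $W\in V^\gamma$ there is $W'\in T_t$ with $W+\theta W=W'+\theta W'$. Taking $\gamma$-components gives $V^\gamma=T_t^\gamma+\theta T_t^{-\gamma}$.

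The space $\mathfrak l^\gamma$ is zero or a single root space, so it lies in $\mathfrak n\cap\mathfrak l$ or in $\theta(\mathfrak n\cap\mathfrak l)$. Since $\mathfrak n\cap\mathfrak l\subset\mathfrak h_t$, it follows from (6.1) that
$$\mathfrak g^\gamma=\mathfrak h_t^\gamma+\theta\mathfrak h_t^{-\gamma}\qquad(\gamma\ne0). \tag{6.2}$$

Let $\nu=\mathfrak h_t^\perp\cap\mathfrak p$. It contains $H$, and $\dim\nu\geq2$ by the hypothesis at $\exp(tH)o$. It is orthogonal to $\mathfrak a_0$ and, by (6.2), to every $\mathfrak g^\gamma$ with $\gamma\ne0$. So some root vanishes on $\mathfrak a_0$. If $\alpha$ is the indivisible positive one, then
$$\nu\subset\mathbb RH\oplus\mathfrak p_\alpha\oplus\mathfrak p_{2\alpha}.$$
The right side is tangent to a rank one symmetric subspace. Its unit vectors are all conjugate under the centralizer of $\mathfrak a_0$ in $K$.

*Step 2: a signature vanishes.* Fix $\gamma\ne0$. For a unit vector $Z\in\nu$, consider the symmetric form
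$$b_Z(E,E')=-\langle[Z,E],\theta E'\rangle\qquad\text{on }\mathfrak g^\gamma .$$
By Step 1, its rank does not depend on $Z$. The two summands in (6.2) are $b_Z$-orthogonal, because $Z\perp[\mathfrak h_t,\mathfrak h_t]$. So the ranks of the two restrictions of $b_Z$ have constant sum. Both ranks are lower semicontinuous, hence constant on the unit sphere of $\nu$, which is connected.

The signature of $b_Z$ on $\mathfrak h_t^\gamma$ (positive index minus negative index) is therefore constant on this sphere. Since $b_{-Z}=-b_Z$, it is zero.

The radical of $b_H$ is $\mathfrak l^\gamma$. By (6.1), the projection of $\mathfrak h_t^\gamma$ to $V^\gamma$ is $(\operatorname{ad}H|_V)^{-1}T_t^\gamma$. As $t\to\infty$ this tends to $T_\infty^\gamma=\mathfrak n\cap V^\gamma$, on which $b_H$ is nondegenerate. So $b_H$ has signature zero on $\mathfrak n\cap V^\gamma$. Summing over $\gamma\ne0$, and using that $H$ is proportional to the vector dual to $\alpha$, we get
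$$\sum_{\beta\in\Sigma^+\setminus\mathbb R\alpha}\dim\mathfrak g_\beta\cdot\operatorname{sign}\langle\beta,\alpha\rangle=0. \tag{6.3}$$

*Step 3: $\alpha$ is simple.* Let $\beta\in\Sigma^+$ satisfy $\langle\beta,\alpha\rangle<0$. The reflected root $s_\alpha\beta$ is $\beta$ plus a positive multiple of $\alpha$. It is therefore positive, has positive product with $\alpha$, and has the same multiplicity as $\beta$.

By (6.3), every root in $\Sigma^+\setminus\mathbb R\alpha$ having positive product with $\alpha$ arises in this way. So $s_\alpha$ permutes $\Sigma^+\setminus\mathbb R\alpha$. It thus has length one, and $\alpha$ is simple.

Now let $\beta\in\Sigma^+\setminus\mathbb R\alpha$ and $\gamma=\beta|_{\mathfrak a_0}$. Since $\alpha$ is simple, all roots in $\beta+\mathbb R\alpha$ are positive, so $\mathfrak g^\gamma\subset\mathfrak n$. Then $T_\infty^\gamma=V^\gamma$, and $T^\gamma=V^\gamma$ by dimension. By (6.1) and $\mathfrak l^\gamma\subset\mathfrak n\cap\mathfrak l\subset\mathfrak h$, we obtain $\mathfrak g^\gamma\subset\mathfrak h$. Together with $\ker\alpha=\mathfrak a_0\subset\mathfrak h$, this gives $\mathfrak s_\alpha\subset\mathfrak h$. ∎

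## 7. Variable type

**Proposition 7.** *If $\mu$ is not constant, then an open part of $M$ lies in an Iwasawa cylinder.*

*Proof.* Work in the frame $g$, and write $B$ in blocks $B_{ij}:\mathfrak p_j\to\mathfrak p_i$. For $x\in M$, $Z\in\mathfrak c$ and $r\in\mathbb R$, put $\sigma_Z=(\operatorname{ad}\mu)^{-1}\sinh(\operatorname{ad}Z)$ on $\mathfrak p_1$, and
$$D_x(Z,r)=\det\begin{pmatrix}1+rB_{00}&rB_{01}\\ \sigma_ZB_{10}&\cosh(\operatorname{ad}Z)+\sigma_ZB_{11}\end{pmatrix}.$$
This is a polynomial in $r$ whose coefficients are combinations of real exponentials in $Z$.

By (F3), $f(t)=D_x(t\mu,t)$. Write $f(t)=\sum_ap_a(t)e^{at}$ with nonzero polynomials $p_a$. Linear independence of the functions $t^je^{at}$ gives
$$D_x(t\mu,r)=\sum_ap_a(r)e^{at}. \tag{7.1}$$
Expanding the determinant at $t=r=0$ gives
$$\partial_r^2\log D_x(t\mu,r)=-|B_{00}|^2,\qquad\partial_r\partial_t\log D_x(t\mu,r)=-|B_{01}|^2. \tag{7.2}$$
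Since $\mu$ is not constant, (2.3) and (7.2) show that some $p_b$ has degree $j\ge1$. Write $p_b(t)=c_0t^j+c_1t^{j-1}+\cdots$.

*Step 1: $f$ is a polynomial.* Let $a$ be an exponent in (7.1). At each $x$ it has the form $\langle Y,\mu(x)\rangle$, with $Y$ in a fixed finite subset of $\mathfrak c$. So for one such $Y$, we have $\langle Y,\mu\rangle=a$ on an open part of $M$, and hence on a collar of it.

Consider the vector field $\tilde Y=g_*Y$ on this collar. By (2.3),
$$\tilde Yu=a,\qquad B\tilde Y=0,\qquad\nabla_v\tilde Y=[\kappa_v,Y]=(\operatorname{ad}\mu)^{-1}\operatorname{ad}(Y)\,\mathrm{pr}_{\mathfrak p_1}Bv .$$
So the integral curves of $\tilde Y$ are geodesics along which $\xi$ is parallel. Since $[Y,\mu]=0$, flowing along $\tilde Y$ for time $s$ and then along $\xi$ for time $t$ gives the map $x\mapsto\exp_x(s\tilde Y+t\xi)$.

By (F3), its Jacobian is $D_x(sY+t\mu,t)$. The chain rule gives the separation identity
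$$D_x(sY+t\mu,t)=\phi(s)f(as+t),\qquad\phi(s)=D_x(sY,0)/f(as).$$
On the right, the coefficients of $t^je^{bt}$ and $t^{j-1}e^{bt}$ are
$$c_0e^{abs}\phi(s)\qquad\text{and}\qquad(jac_0s+c_1)e^{abs}\phi(s).$$
The left side shows that both are combinations of exponentials in $s$ with constant coefficients. Since $\phi(0)=1$, this forces $a=0$. Thus $f$ is a polynomial.

By (7.1) and (7.2),
$$B_{01}=0,\qquad D_x(t\mu,0)=1. \tag{7.3}$$
The same argument applies to the parallel hypersurfaces, so (7.3) holds throughout $U$.

*Step 2: $u$ factors through an Iwasawa projection.* Choose $o$ so that $\mu$ has constant rank near $o$. Define $\Gamma':U\to\mathcal O$ by $\Gamma'(x)=\operatorname{Ad}(g(x))H$. In the frame $g$, its differential is $v\mapsto[v+\kappa_v,H]$. This is injective on $\mathfrak p_1$, and vanishes on $\mathfrak p_0$ because $B_{10}=0$. So the image $\Lambda'$ is locally a submanifold of dimension $\dim\mathfrak p_1$.

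Since $d\mu(\mathfrak p_1)=0$, the restriction of $\Gamma'$ to the submanifold $\{\mu=H\}$ is still a submersion to $\Lambda'$. At points of this submanifold, the tangent space of $\Lambda'$ is $T(B_{11})$ in the frame $g$. It is Lagrangian, and $d_{T(B_{11})}(tH)=1$ by (7.3).

Lemmas 3 and 4 give an Iwasawa algebra with $H\in\mathfrak a\subset\mathfrak p$ and $\Lambda'\subset\operatorname{Ad}(N)H$ near $H$. Hence $g(x)\in NG_H$. The group $G_H$ fixes $\mathfrak c$ pointwise, and so $\mathfrak c\subset\mathfrak a$ by maximality of $\mathfrak a$. Therefore
$$\Gamma(x)\in\operatorname{Ad}(N)\mathfrak c\subset\mathfrak a\oplus\mathfrak n .$$
By (F1), $\mathfrak n\subset\mathfrak h$. So locally $u=\bar u\circ\eta$, where $|\nabla\bar u|=1$ on an open subset of $\mathfrak a$.

*Step 3.* By (1.1), at every point of $\{\bar u=0\}$,
$$f(t)=e^{-2t\rho(\nabla\bar u)}\det(1+t\nabla^2\bar u).$$
Since $f$ is a polynomial, $\rho(\nabla\bar u)=0$ there, and hence along the normal lines. Thus $\Delta\bar u=h(\bar u)$.

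By Segre's theorem, $\{\bar u=0\}$ is an open part of a hyperplane or of a round cylinder $\{|\mathrm{pr}_{\mathfrak v}(Z-Z_0)|=r\}$ with $\dim\mathfrak v\ge2$. A hyperplane would give constant type. The values of $\nabla\bar u$ span $\mathfrak v$, so $\mathfrak v\subset\ker\rho$. Taking $\exp(Z_0)o$ as base point finishes the proof. ∎

## 8. Proofs of the main results

A connected analytic hypersurface that shares an open part with a closed analytic hypersurface is contained in it. So it suffices to establish (A) or (B) for an open part of $M$.

**Proof of the Theorem.** Homogeneous hypersurfaces are isoparametric, and so are those in (B) and (C), by Section 1. Conversely, let $M$ be isoparametric. If $\mu$ is not constant, Proposition 7 gives (B). Assume that $\mu$ is constant.

Suppose first that all orbits of $\mathfrak h$ have codimension at least two. By Proposition 6, $\mathfrak s_\alpha$ is tangent to an open part of $M$, hence to all of $M$ by analyticity. Near each point, the signed distance from $M$ then factors through $\pi_\alpha$. This gives (C).

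Otherwise, the orbits have codimension at most one on an open dense subset of $X$. Since $\mathfrak h$ annihilates $u$, the connected group $J$ with Lie algebra $\mathfrak h$ has cohomogeneity one.

Its closure $\bar J$ normalizes $J$. If $\bar J$ were transitive, the orbits of $J$ would form a Riemannian foliation of codimension one. As $X$ is simply connected, there would be a nonconstant continuous $J$-invariant function, contradicting transitivity of $\bar J$. So $\bar J$ also has cohomogeneity one.

At generic points of $U$, the orbits of $\bar J$ are therefore tangent to the level sets of $u$. Its Lie algebra thus annihilates $u$, and $\bar J=J$. There are at most two singular orbits, so $M$ shares an open part with a hypersurface orbit. This gives (A). ∎

**Proof of the Corollary.** By the table of root multiplicities [He], the hypothesis says that every $X_\alpha$ is a real or complex hyperbolic space. It is real exactly when $2\alpha$ is not a root.

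If $M'\subset X_\alpha$ is homogeneous, so is $\pi_\alpha^{-1}(M')$. Indeed, the connected isometry group of $X_\alpha$ is induced by a subgroup of $G$ normalizing $\mathfrak s_\alpha$.

(1) By [Ca], every connected isoparametric hypersurface of $\mathbb RH^n$ is an open part of a homogeneous one. By [DDS], those of $\mathbb CH^n$ are the open parts of homogeneous hypersurfaces and of tubes around the orbits through $o$ of $\mathfrak a\oplus(\mathfrak g_\alpha\ominus\mathfrak v)\oplus\mathfrak g_{2\alpha}$. The preimages of these tubes under $\pi_\alpha$ are the stated tubes with $\mathfrak v\subset\mathfrak g_\alpha$. The Iwasawa cylinders are the stated tubes with $\mathfrak v\subset\ker\rho$.

(2) For a reduced root system, (C) implies (A). In rank at most two, $\dim\ker\rho\le1$, so (B) does not occur. In rank at least three, Iwasawa cylinders exist and have nonconstant principal curvatures [DS].

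(3) In case (C), $X_\alpha$ is totally geodesic and tangent to the normal of $\pi_\alpha^{-1}(M')$. So the principal curvatures of $M'$ are among those of $M$, and are constant. By [Ca] and [DDS, Corollary 1.3], $M'$ is then an open part of a homogeneous hypersurface, which gives (A).

In case (B), the principal curvatures include the numbers $\beta(\zeta)$ for $\beta\in\Sigma^+$, where $\zeta$ ranges over an open subset of the unit sphere of $\mathfrak v$ [DS, §2.2]. They are constant only if every root vanishes on $\mathfrak v$. Then the cylinder is the product of a round cylinder in the Euclidean factor with the other factor, and is homogeneous. ∎
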